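\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{Online Scheduling with Rejection to Minimize Weighted Flow-time\\ on Polytopes, Networks and General Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the online minimization of total weighted flow-time when jobs compete for resources in an arbitrary way. Examples are polytope scheduling, coflows and packets in general networks, and job shops. To our knowledge, none of these problems was known to admit a constant competitive ratio in full generality under any constant amount of resource augmentation. Rejecting a small fraction of the weight was known to suffice when every job occupies a single machine.

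We show that rejection suffices in every scheduling environment that is closed under deleting jobs and shifting time. One deterministic clairvoyant algorithm rejects at most an $\eps$-fraction of the total weight, uses no extra speed, and is $O(1/\eps^2)$-competitive. The hidden constant is absolute, and the dependence on $\eps$ is optimal for deterministic algorithms over this class. For polytope scheduling and for coflows in general networks, we also obtain the ratio $O(1/\eps^3)$ in polynomial time.
\end{abstract}

\section{Introduction}

This paper concerns online scheduling in systems where a job may need many resources, at once or one after another. Job $j$ arrives at time $r_j$ with a weight $w_j$, and the goal is to minimize $\sum_j w_j(C_j-r_j)$, where $C_j$ is its completion time. A standard abstraction is the \emph{polytope scheduling problem} of Im, Kulkarni and Munagala~\cite{IKM}, in which the processing rates must at all times lie in a given downward-closed polytope. Other examples are coflows, packets crossing a network, and jobs passing through a shop.

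A constant competitive ratio is impossible even on one preemptive machine~\cite{BC,Lin}. The usual remedy is to give the algorithm extra speed~\cite{KP}. This works on preemptive unrelated machines~\cite{CGKM,AGK} and on polytopes with special structure. For a general polytope, the guarantee of~\cite{IKM} is a ratio of $O(\log n)$ with speed $O(\log n)$, where $n$ is the number of jobs. Which polytopes allow constant guarantees has been a recurring question~\cite{IKM,CIP,JLZ}. For coflows in networks, Chowdhury et al.~\cite{CKPYY} call online weighted flow-time ``the next major challenge''.

In the \emph{rejection model} of Choudhury et al.~\cite{CDGK}, the algorithm may discard an $\eps$-fraction of the total weight, and it is compared with a schedule that completes every job. Lucarelli et al.~\cite{LMTST} and, independently, Gupta, Kumar and Li~\cite{GKL} proved that rejection alone gives the ratio $O(1/\eps^3)$ on non-preemptive unrelated machines. Both algorithms begin by sending each job to the queue of one machine, a step with no analogue for a general polytope or network. The authors of~\cite{GKL} remark that rejection seems more powerful than extra speed, but that no formal connection is known. In which environments, then, does rejection give a constant competitive ratio?

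\subsection{Our Results and Approach}

It does so in every environment where deleting jobs from a schedule, or shifting it in time, leaves it valid. Section~\ref{sec:def} gives the exact definition.

\begin{theorem}\label{thm:main}
For every scheduling environment and every $0<\eps<1$, there is a deterministic online algorithm that rejects at most an $\eps$-fraction of the total weight and is $O(1/\eps^2)$-competitive for weighted flow-time. The hidden constant does not depend on the environment.
\end{theorem}

The theorem covers arbitrary polytopes, coflows and packet routing in arbitrary networks, job shops with or without preemption, and parallel jobs with any number of resources. It also compares the two models of augmentation. For clairvoyant weighted flow-time in these environments, rejection always yields a constant ratio, whereas constant extra speed sometimes does not~\cite{LTST}.

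As is customary in competitive analysis, Theorem~\ref{thm:main} places no limit on computation: the algorithm repeatedly solves an offline problem on jobs that have already arrived. When the constraints are polyhedral, a linear program can replace this step.

\begin{theorem}\label{thm:poly}
For polytope scheduling, and for coflow scheduling in arbitrary capacitated networks, there is a deterministic polynomial-time online algorithm that rejects at most an $\eps$-fraction of the total weight and is $O(1/\eps^3)$-competitive.
\end{theorem}

A short example shows that the ratio in Theorem~\ref{thm:main} cannot be improved for the class as a whole.

\begin{theorem}\label{thm:lb}
In a non-preemptive open shop with two machines, every deterministic algorithm that rejects at most an $\eps$-fraction of the total weight, $\eps\le 1/16$, has competitive ratio $\Omega(1/\eps^2)$.
\end{theorem}

Our algorithms are centralized and clairvoyant. We do not resolve which polytopes admit a constant ratio with extra speed and no rejection.

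The algorithm lets jobs accumulate until it sees, in hindsight, a cheap schedule that would already have finished nearly all of them. While no such schedule exists, the optimum is also paying, so the wait is affordable. The algorithm then cuts this schedule into \emph{blocks} and replays the blocks one at a time, treating the whole system as a single machine. The blocks come from disjoint intervals of the past, so the long-run load on this machine is at most one, or $1+\eps$ in the polynomial-time version.

Two difficulties remain. A running block may hold up more valuable ones, and a fully loaded machine never works off a backlog. These are the difficulties that Lucarelli et al.~\cite{LMTST} overcome for individual jobs. Their key idea is that one rejection rule can stand in for preemption and a second one for extra speed. We lift both rules from jobs to schedules.

Their \emph{preempt rule}, which goes back to~\cite{LTST}, rejects the running job once $1/\eps$ times its weight has arrived. We compare the arriving weight with the weight \emph{in progress} in the replayed schedule, and we reject only jobs in progress. The rest of the block is resumed later.

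Their \emph{weight-gap rule} simulates speed by rejecting waiting jobs of low density. Our \emph{backlog rule} does this at all density levels at once. It discards the blocks at a level once that level has been busy for $1/\eps$ times its initial backlog. As with the definitive completion times of~\cite{LMTST}, departed jobs stay in the accounts: a block never loses priority when its jobs leave. A general environment has no linear program to dualize, so we replace their dual fitting by a direct lower bound on the optimum and an integration over density levels.

\subsection{Related Works}

With extra speed, constant ratios are known for several classes of polytopes. Speed $e+\eps$ suffices for monotone polytopes~\cite{IKM}, speed $1+\eps$ under a substitutes condition~\cite{CIP}, and speed $2+\eps$ for graph scheduling~\cite{DM}. J\"ager, Lindermayr and Zondervan~\cite{JLZ} recently obtained speed $2+\eps$ for support-submodular polytopes, and speed $2k+\eps$ for binary packing constraints with $k$ ones per column. The algorithms of~\cite{IKM,JLZ} are non-clairvoyant. On general polytopes, deterministic non-clairvoyant algorithms need speed $\Omega(\sqrt{\log n})$~\cite{IKM}. In networks, Goel et al.~\cite{GHPT} match the optimal total flow-time of file transfers with logarithmically larger capacities. Antoniadis et al.~\cite{ABC} show that without augmentation no constant ratio is possible for the average flow-time of packets, even on a line.

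With rejection, earlier results treat load and maximum flow-time~\cite{CDGK} and $\ell_p$-norms~\cite{CDK} under restricted assignment, maximum weighted flow-time on related machines~\cite{LMTSTmax}, and total flow-time on unrelated machines~\cite{LTST,LMTSTunw,LMTST,GKL}. Choudhury et al.~\cite{CDGK} already observe that speed-augmentation results for immediate dispatch on unrelated machines carry over to their model.

General reductions from online to offline scheduling by batching are classical for makespan~\cite{SWW} and weighted completion time~\cite{HSSW,KLSSV}. They may delay a job in proportion to its release time, which flow-time does not tolerate. Theorem~\ref{thm:main} is a reduction of this kind for flow-time. Arguing level by level is a standard way to analyze Highest Density First; see~\cite{BLMP} for that policy. The rounding in Theorem~\ref{thm:poly} uses the familiar devices of $\alpha$-points and stretching~\cite{HSSW,CKPYY}. Theorem~\ref{thm:lb} adapts the usual example of a long job followed by many short ones, as described in~\cite{GKL}.

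\section{Definitions and Notations}\label{sec:def}

\subsection{Problem definition}

A finite set $\mathcal J$ of jobs arrives online. Job $j$ has a release time $r_j$ and a weight $w_j>0$. A \emph{scheduling environment} specifies the \emph{valid} schedules of each set of jobs. A schedule gives each of its jobs an execution (machines, routes, rates, pauses) that occupies a bounded interval of time. The job is \emph{in progress} in the interior of that interval. Validity refers only to the resource constraints. A valid schedule is \emph{feasible} if no job starts before its release time. We require three properties.
\begin{description}
\item[(E1)] Deleting jobs from a valid schedule leaves a valid schedule.
\item[(E2)] A valid schedule remains valid when shifted in time, and it can be started whenever no job is in progress.
\item[(E3)] Every job $j$ has a valid schedule on its own, and every execution of $j$ lasts at least a given time $\tau_j>0$.
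\end{description}

At time $r_j$ the algorithm learns $w_j$, $\tau_j$ and the valid schedules of the jobs released so far. As in~\cite{LMTST,GKL}, it may reject a job at any time, even one in progress. The job then frees its resources at once and never returns. In our upper bounds, the flow-time of a rejected job runs until its rejection and is included in the cost. The adversary chooses a feasible schedule of all of $\mathcal J$.

The following are scheduling environments.
\begin{itemize}
\item \emph{Fluid environments.} A job consists of tasks, and task $f$ has a size $p_f>0$. The vector of task rates must lie in a downward-closed polytope $\mathcal P$ that allows each task a positive rate. A job completes when all its tasks do (compare~\cite{LLM}). With one task per job, this is polytope scheduling. If $\mathcal P$ is the set of rate vectors routable in a capacitated network, on given paths or as a multicommodity flow, it is coflow scheduling.
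\item \emph{Packet routing} in any network, with given or free paths, provided that a packet can wait at its source before it enters the network.
\item \emph{Job shops, flow shops and open shops}, with or without preemption.
\item \emph{Parallel jobs} on heterogeneous machines with any number of resources. A job may be rigid, moldable, or a precedence graph of tasks.
\end{itemize}
The definition excludes capacities that vary over time and precedence constraints between different jobs. If time is slotted, as in packet routing, we take $\tau_j=1$. The algorithm of Theorem~\ref{thm:main} then acts only at integer times, so integer shifts suffice in (E2).

\subsection{Plans and tests}

Fix $0<\eps<1$. For a set $B$ of jobs, let
\[
w(B)=\sum_{j\in B}w_j,\qquad \Phi_B(t)=\sum_{j\in B}w_j\,(t-r_j)^+ .
\]
We use two further parameters, a \emph{stretch} $c\in[1,1+\eps]$ and an \emph{accuracy} $\gamma\ge1$. For Theorem~\ref{thm:main} both equal $1$.

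Let $B$ be a nonempty set of jobs released before time $t$. A \emph{plan} for $(B,t)$ consists of a set $S\subseteq B$, times $d_j\in(r_j,t]$ for $j\in S$, and a valid schedule that executes each $j\in S$ within $[c\,r_j,\,c\,d_j]$, such that
\begin{equation}\label{eq:plan}
w(B\setminus S)\le\eps\,w(B)\qquad\text{and}\qquad \sum_{j\in S}w_j(d_j-r_j)\le\eps\,\Phi_B(t).
\end{equation}
A \emph{test} on $(B,t)$ either returns a plan or fails. It must return a plan whenever some $S\subseteq B$ has a feasible schedule with completion times $C_j\le t$ and
\begin{equation}\label{eq:test}
w(B\setminus S)\le\frac{\eps}{\gamma}\,w(B)\qquad\text{and}\qquad \sum_{j\in S}w_j(C_j-r_j)\le\frac{\eps}{\gamma}\,\Phi_B(t).
\end{equation}

\subsection{Notations}

\begin{itemize}
\item $W=w(\mathcal J)$ is the total weight.
\item $C_j^*$ is the completion time of $j$ in the adversary's schedule. We write $\OPT(B)=\sum_{j\in B}w_j(C^*_j-r_j)$ and $\OPT=\OPT(\mathcal J)$.
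\item For a plan, $S[x,y)=\{j\in S: x\le r_j<y\}$.
\item For a plan, $\pi(v)=w(\{j\in S: r_j<v<d_j\})$ is the weight \emph{crossing} $v$. By~\eqref{eq:plan},
\begin{equation}\label{eq:pi}
\int\pi(v)\,dv\le\eps\,\Phi_B(t).
\end{equation}
\end{itemize}

\section{The Algorithm}

The \emph{batching} policy turns jobs into blocks. The \emph{scheduling} policy chooses the block to run. The \emph{rejection} policies interrupt and discard blocks. The algorithm below rejects weight at most $11\eps W$, and we rescale $\eps$ at the end.

\subsection{Batching policy}

Jobs are collected in \emph{periods}. If a job is released while no period is open, a period opens. Let $B$ be the current job set of the open period, let $r$ be the latest release time in $B$, and let $\tau=\min_{j\in B}\tau_j$. Until the next release, the algorithm tests $(B,t)$ at the times $t=r+2^h\tau$, $h=0,1,2,\dots$. It also tests $(B,t)$ at the next release time $t$, before looking at the jobs released then. If that test fails, these jobs join $B$. Otherwise they open the next period.

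The period \emph{closes} at the first time $s$ at which a test returns a plan. Every period closes: after the last release, a fixed schedule that runs the jobs of $B$ one by one satisfies~\eqref{eq:test} for all large $t$.

At time $s$ the algorithm rejects $B\setminus S$ and cuts the plan from right to left. Set $v_0=s$. As long as some job of $S$ is released before $v_{i-1}$, let $v_i$ be the latest release time $v<v_{i-1}$ of a job of $S$ such that
\begin{equation}\label{eq:cut}
\pi(v)\le\eps\,w\bigl(S[v,v_{i-1})\bigr).
\end{equation}
Such a time exists because $\pi$ vanishes at the earliest release time in $S$. The jobs of $S[v_i,v_{i-1})$ with $d_j>v_{i-1}$ are rejected. The others, if there are any, form a \emph{block} $K$. Its \emph{slot} is $[o_K,e_K)=[v_i,v_{i-1})$, its weight $w_K$ is the total weight of these jobs, and its length is $p_K=c\,(e_K-o_K)$. The block is \emph{delivered} at time $s_K=s$. Each slot lies between the opening and the closing of its period, so all slots are pairwise disjoint.

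\begin{lemma}\label{lem:cut}
A period with job set $B$ and closing time $s$ has the following properties.
\begin{description}
\item[(Property 1)] The batching policy rejects weight at most $2\eps\,w(B)$.
\item[(Property 2)] If $K$ is one of its blocks and $o_K<v<e_K$, then the jobs of $K$ with $r_j\ge v$ have total weight at most $\pi(v)/\eps$.
\item[(Property 3)] Its blocks satisfy $\sum_K w_K(s-o_K)\le2\,\Phi_B(s)$.
\end{description}
\end{lemma}

\begin{proof}
The set $B\setminus S$ has weight at most $\eps w(B)$. Every other rejected job crosses some $v_i$ with $i\ge1$, since $d_j\le v_0$. By~\eqref{eq:cut}, $\sum_{i\ge1}\pi(v_i)\le\eps w(S)$. This proves Property~1.

For Property~2 we may assume that $S[v,e_K)$ is nonempty. Let $r$ be its earliest release time. Since $r>o_K$, the time $r$ violates~\eqref{eq:cut}, so $\pi(r)>\eps w(S[v,e_K))$. A job that crosses $r$ was released before $v$, so it also crosses $v$. Hence $\pi(v)\ge\pi(r)$, and Property~2 follows.

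By Property~2,
\[
\sum_{j\in K}w_j(r_j-o_K)=\int_{o_K}^{e_K}w(\{j\in K:r_j\ge v\})\,dv\le\frac1\eps\int_{o_K}^{e_K}\pi(v)\,dv .
\]
By~\eqref{eq:pi}, the sum of the right-hand sides over the blocks is at most $\Phi_B(s)$. Adding $\sum_K\sum_{j\in K}w_j(s-r_j)\le\Phi_B(s)$ gives Property~3.
\end{proof}

\subsection{Scheduling policy}

A delivered block waits in a \emph{buffer} until it is \emph{admitted} to a \emph{queue}. Let $A(t)$ be the total weight in the buffer at time $t$. An admitted block $K$ has
\begin{itemize}
\item a \emph{position} $v$ in its slot, initially $o_K$;
\item a \emph{remaining length} $q_K=c\,(e_K-v)$;
\item a \emph{remaining weight} $R_K=w(\{j\in K:r_j\ge v\})$;
\item a \emph{priority} $\delta_K$, initially its density $w_K/p_K$.
\end{itemize}

At most one block runs at a time. To run $K$ from position $v$, restrict the schedule of its plan to the jobs of $K$ with $r_j\ge v$, shift it so that time $cv$ becomes the present, and execute it. The position advances at rate $1/c$, so $q_K$ decreases at rate $1$. The block \emph{finishes} when $q_K=0$. Unless it is interrupted, it holds the system until then, even if none of its jobs remain.

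At each time $t$, the algorithm takes the following steps in order.
\begin{enumerate}
\item Blocks delivered at $t$ enter the buffer.
\item If the running block has finished, it leaves. Otherwise the preempt rule may interrupt it.
\item If no block is running and the buffer is nonempty, then $t$ is a \emph{checkpoint}. All blocks in the buffer are admitted, and the backlog rule is applied.
\item If no block is running and the queue is nonempty, a block of highest priority leaves the queue and starts to run.
\end{enumerate}
The buffer is empty whenever a run starts. Let $u_1<\dots<u_N$ be the checkpoints. Since each checkpoint empties the buffer, $N$ is at most the number of periods. Let $\delta(t)$ be the priority of the block running at time $t$ after these steps, and let $\delta(t)=0$ if there is none.

\subsection{Rejection policies}

\begin{enumerate}
\item \textbf{Preempt rule.} Let $K$ be the running block, let $v<e_K$ be its current position, and let $\pi$ belong to its plan. As soon as
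\[
A(t)>0\qquad\text{and}\qquad A(t)\ge\pi(v)/\eps ,
\]
the block is interrupted and returns to the queue. Its jobs that cross $v$ and are still present are rejected. If now $R_K>2\delta_Kq_K$, then $K$ is \emph{promoted}: its priority becomes $R_K/q_K$.

\item \textbf{Backlog rule.} The \emph{cohort} $H_i$ consists of the blocks admitted at $u_i$ and the block promoted at $u_i$, if any. Each member is recorded with its priority and remaining length at that time. Set $H_{N+1}=\emptyset$. For $\lambda>0$, let $V_i(\lambda)$ be the sum of the recorded lengths in $H_i$ and in $H_{i+1}$ whose recorded priority is at least $\lambda$.

The \emph{anchor} of level $\lambda$ at checkpoint $u_k$ is the smallest $i\le k$ such that $\delta(t)\ge\lambda$ for all $t\in[u_i,u_k)$. At $u_k$, consider each block $K$ in the queue, and let $i$ be the anchor of level $\delta_K$. If
\[
i<k\qquad\text{and}\qquad u_k-u_i\ge V_i(\delta_K)/\eps ,
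\]
then $K$ is \emph{discarded} and its remaining jobs are rejected.
\end{enumerate}

Both rules can be applied online. In the preempt rule a first such time exists, because $A$ and $\pi$ are step functions and $\pi(v)$ is at most its value just after $v$. Every interruption happens at a checkpoint. In the backlog rule, $i<k$ ensures that $H_{i+1}$ is already known.

When a block stops at position $v$, its jobs with $d_j\le v$ have left, those crossing $v$ are rejected, and those with $r_j\ge v$ have not started. So no job is in progress, and by (E1) and (E2) the next run is allowed. All jobs of a block are released before it is delivered, so release times are respected. Finally, promotions ensure that
\begin{equation}\label{eq:inv}
R_K\le2\,\delta_Kq_K\qquad\text{for every block $K$ in the queue.}
\end{equation}

The next lemma says that a busy level gains little backlog after its first two cohorts.

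\begin{lemma}\label{lem:cons}
Let $i$ be the anchor of level $\lambda>0$ at $u_k$. Let $D$ be the total remaining length of the blocks discarded at $u_i,\dots,u_k$ with priority at least $\lambda$. Let $Q$ be the total remaining length of the blocks of priority at least $\lambda$ in the queue after Step~3 at $u_k$. Then
\[
D+Q\le V_i(\lambda)+\eps\,(u_k-u_i).
\]
\end{lemma}

\begin{proof}
Call a queued or running block \emph{high} if its priority is at least $\lambda$. We follow the total remaining length of the high blocks.

There is no high block just before $u_i$. This is clear if $i=1$. Otherwise, by the minimality of $i$, we have $\delta(t)<\lambda$ for some $t\in[u_{i-1},u_i)$. Between consecutive checkpoints nothing is admitted or promoted, and the running block has the highest priority. So there is no high block during $[t,u_i)$.

The cohorts $H_i$ and $H_{i+1}$ add length at most $V_i(\lambda)$. A promotion at one of $u_{i+1},\dots,u_k$ adds nothing, since the promoted block was running and hence already high.

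It remains to count the blocks admitted at $u_{i+2},\dots,u_k$, when $k\ge i+2$. The buffer was emptied at $u_i$ and was nonempty at $u_{i+1}$, so some period closed in $(u_i,u_{i+1}]$. The blocks in question come from later periods. Their slots are therefore disjoint subintervals of $[u_i,u_k]$, and their total length is at most $(1+\eps)(u_k-u_i)$.

High blocks run throughout $[u_i,u_k)$, which removes length exactly $u_k-u_i$. The rest of the added length is $D+Q$.
\end{proof}

\begin{lemma}\label{lem:preempt}
The preempt rule rejects weight at most $\eps W$. Moreover, $\int\delta(t)\,dt\le2W$.
\end{lemma}

\begin{proof}
Consider an interruption of $K$ at position $v$ with buffer weight $A$. It rejects weight at most $\pi(v)\le\eps A$. The run began with an empty buffer and so had positive duration. Hence $o_K<v<e_K$, and Property~2 gives $R_K\le\pi(v)/\eps\le A$. The buffer is emptied at every interruption, so the values $A$ sum to at most $W$. This proves the first claim. It also shows that the values $R_K$ over all promotions sum to at most $W$.

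Whenever a priority is set, at an admission or a promotion, it equals the current ratio $R_K/q_K$. The block then runs with that priority for time at most $q_K$, which contributes at most $R_K$ to $\int\delta(t)\,dt$. Admissions contribute at most $W$ in total, and so do promotions.
\end{proof}

\begin{lemma}\label{lem:backlog}
The backlog rule rejects weight at most $8\eps W$.
\end{lemma}

\begin{proof}
For a discarded block $K$, let $\delta_K$ and $q_K$ denote their values when it is discarded. Suppose that this happens at $u_k$ with anchor $i$. Let $m\ge k$ be the largest index such that $\delta(t)\ge\delta_K$ on $[u_i,u_m)$, and put $I_K=[u_i,u_m]$. The anchor of level $\delta_K$ at $u_m$ is also $i$, and the backlog rule gives $V_i(\delta_K)\le\eps|I_K|$. By Lemma~\ref{lem:cons}, the blocks discarded during $I_K$ with priority at least $\delta_K$ have total remaining length at most $2\eps|I_K|$. We say that $K$ \emph{covers} these blocks. In particular it covers itself.

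Fix $\lambda>0$ and consider the discarded blocks of priority at least $\lambda$. Repeatedly select a block of lowest priority among those not covered by a selected block.

The intervals of the selected blocks are disjoint. Indeed, suppose that $K'$ is selected after $K$ and that $I_{K'}$ meets $I_K$. Then $\delta_{K'}\ge\delta_K$. So $I_K\cup I_{K'}$ is an interval between two checkpoints on which $\delta(t)\ge\delta_K$, except possibly at its right endpoint. The minimality of $i$ and the maximality of $m$ give $I_{K'}\subseteq I_K$. Then $K$ covers $K'$, a contradiction.

It follows that
\[
\sum_{K\text{ discarded}:\ \delta_K\ge\lambda}q_K\le2\eps\,\bigl|\{t:\delta(t)\ge\lambda\}\bigr| .
\]
Integrating over $\lambda$ and using Lemma~\ref{lem:preempt}, we get
\[
\sum_{K\text{ discarded}}\delta_Kq_K\le2\eps\int\delta(t)\,dt\le4\eps W .
\]
The lemma now follows from~\eqref{eq:inv}.
\end{proof}

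\section{Analysis}

Until it completes or is rejected, a job is in an open period, in the buffer, in the queue, or in the running block. The weighted time spent in open periods is
\[
\Phi=\sum_{\text{periods}}\Phi_B(s),
\]
where $B$ is the final job set of a period and $s$ is its closing time. Lemma~\ref{lem:opt} compares $\Phi$ with the optimum, and it is the only step that involves the adversary. Lemmas~\ref{lem:buffer}--\ref{lem:queue} bound the other three parts of the cost in terms of $\Phi$. We use $c\le2$ throughout.

\begin{lemma}\label{lem:opt}
It holds that $\Phi\le(2\gamma/\eps)\,\OPT$.
\end{lemma}

\begin{proof}
Fix a period with final job set $B$. Let $t_0$ be its opening time and let $t_1<\dots<t_\ell=s$ be its test times. Let
\[
G(t)=\sum_{j\in B}w_j\bigl(\min\{t,C_j^*\}-r_j\bigr)^+\le\OPT(B)
\]
be the cost that the adversary has paid for $B$ by time $t$. We show by induction that
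\begin{equation}\label{eq:ind}
G(t_i)\ge\frac\eps\gamma\,\Phi_B(t_i)\qquad\text{for }0\le i<\ell .
\end{equation}
Both sides vanish for $i=0$. Let $1\le i<\ell$, and let $B_i$ be the set tested at $t_i$. It consists of the jobs of $B$ released before $t_i$, so $\Phi_{B_i}(t_i)=\Phi_B(t_i)$. Every release time in $(t_0,s)$ is a test time, so all jobs of $B_i$ are released by $t_{i-1}$.

Let $S=\{j\in B_i:C^*_j\le t_i\}$. By (E1), the adversary's schedule restricted to $S$ is feasible. The test failed, so this schedule violates one of the inequalities in~\eqref{eq:test}. If it violates the second, then~\eqref{eq:ind} is immediate. Suppose it violates the first. The jobs of $B_i\setminus S$ are pending for the adversary throughout $[t_{i-1},t_i]$, so
\[
G(t_i)-G(t_{i-1})\ge\frac\eps\gamma\,w(B_i)\,(t_i-t_{i-1})=\frac\eps\gamma\bigl(\Phi_B(t_i)-\Phi_B(t_{i-1})\bigr).
\]
The induction hypothesis now gives~\eqref{eq:ind}.

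Let $r\le t_{\ell-1}$ be the last release time in $B$, and let $\tau=\min_{j\in B}\tau_j$. If $t_{\ell-1}=r$, then $s\le r+\tau$, and (E3) gives $\Phi_B(s)\le\Phi_B(t_{\ell-1})+\OPT(B)$. Otherwise $t_{\ell-1}=r+2^h\tau$ for some $h$, and $s\le r+2^{h+1}\tau$, which gives $\Phi_B(s)\le2\Phi_B(t_{\ell-1})$. In both cases~\eqref{eq:ind} yields $\Phi_B(s)\le(2\gamma/\eps)\OPT(B)$. The periods partition $\mathcal J$, so summing over them proves the lemma.
\end{proof}

\begin{lemma}\label{lem:buffer}
The weighted time spent in the buffer is at most $2\Phi$. The weighted time spent in running blocks is at most $\sum_Kw_Kp_K\le4\Phi$.
\end{lemma}

\begin{proof}
Suppose that the buffer is nonempty after the steps at time $t$. Then some block is running at some position $v$, and $A(t)<\pi(v)/\eps$. Each position of each slot is traversed at most once, at rate $1/c$. By~\eqref{eq:pi},
\[
\int A(t)\,dt\le\frac c\eps\sum_{\text{periods}}\int\pi(v)\,dv\le c\,\Phi .
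\]
A block $K$ runs for total time at most $p_K\le c\,(s_K-o_K)$, so the second claim follows from Property~3.
\end{proof}

\begin{lemma}\label{lem:square}
It holds that $\sum_{i=1}^N\int_0^\infty V_i(\lambda)^2\,d\lambda\le160\,\Phi$.
\end{lemma}

\begin{proof}
Let $X_i(\lambda)$ be the total length of the blocks admitted at $u_i$ with priority at least $\lambda$. Let $Y_i(\lambda)$ be the remaining length of the block promoted at $u_i$, if there is one and its new priority is at least $\lambda$, and $0$ otherwise. Then $V_i=X_i+Y_i+X_{i+1}+Y_{i+1}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
\sum_i\int V_i^2\,d\lambda\le8\sum_i\int\bigl(X_i^2+Y_i^2\bigr)\,d\lambda .
\end{equation}

Let $K$ and $L$ range over the blocks admitted at $u_i$. The slots of the blocks $L$ with $o_L\ge o_K$ are disjoint subintervals of $[o_K,u_i]$. Therefore
\[
\int X_i^2\,d\lambda=\sum_{K,L}p_Kp_L\min\Bigl\{\frac{w_K}{p_K},\frac{w_L}{p_L}\Bigr\}
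\le2\sum_Kw_K\sum_{L:\,o_L\ge o_K}p_L\le2c\sum_Kw_K(u_i-o_K).
\]
Write $u_i-o_K=(u_i-s_K)+(s_K-o_K)$. Over all blocks, the weighted sum of the first terms is the buffer cost, which is at most $2\Phi$. The weighted sum of the second terms is at most $2\Phi$ by Property~3. Hence $\sum_i\int X_i^2\,d\lambda\le16\Phi$.

A promotion of $K$ with remaining weight $R$ and remaining length $q$ has $\int Y_i^2\,d\lambda=Rq\le w_Kq$. Let $R'\ge R$ and $q'$ be the remaining weight and length when the priority of $K$ was previously set. The promotion requires $R>2(R'/q')\,q$, so $q<q'/2$. All promotions of $K$ thus contribute at most $w_Kp_K$ together. By Lemma~\ref{lem:buffer}, $\sum_i\int Y_i^2\,d\lambda\le4\Phi$. Substituting both bounds in~\eqref{eq:cs} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:queue}
The weighted time spent in the queue is at most $\frac{12}\eps\sum_{i=1}^N\int_0^\infty V_i(\lambda)^2\,d\lambda$.
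\end{lemma}

\begin{proof}
Let $t\in[u_k,u_{k+1})$, where $u_{N+1}=\infty$. Assign each block $K$ that is in the queue at time $t$ to the anchor of level $\delta_K$ at $u_k$. Let $Q_i(\lambda,t)$ be the total remaining length of the blocks assigned to $i$ whose priority is at least $\lambda$. By~\eqref{eq:inv}, the weight in the queue at time $t$ is at most
\begin{equation}\label{eq:q}
2\sum_{K\text{ in the queue}}\delta_Kq_K=2\sum_i\int_0^\infty Q_i(\lambda,t)\,d\lambda .
\end{equation}

Suppose that $Q_i(\lambda,t)>0$. Among the blocks it counts, let $K$ have the lowest priority $\mu\ge\lambda$. This block was not discarded at $u_k$, so $u_k-u_i\le V_i(\mu)/\eps$; this also holds if $i=k$. By Lemma~\ref{lem:cons}, the blocks of priority at least $\mu$ have total remaining length at most $2V_i(\mu)$ after Step~3 at $u_k$. Nothing is admitted or promoted in $(u_k,t]$, so $Q_i(\lambda,t)\le2V_i(\mu)$. Since $K$ is waiting, blocks of priority at least $\mu$ run throughout $[u_k,t)$, so also $t-u_k\le2V_i(\mu)$.

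The function $V_i$ is non-increasing. Hence $Q_i(\lambda,t)>0$ implies
\[
Q_i(\lambda,t)\le2V_i(\lambda)\qquad\text{and}\qquad u_i\le t\le u_i+3V_i(\lambda)/\eps .
\]
Thus $\int Q_i(\lambda,t)\,dt\le6V_i(\lambda)^2/\eps$. Integrating~\eqref{eq:q} over time proves the lemma.
\end{proof}

\begin{corollary}\label{cor:all}
Given a test of accuracy $\gamma$ and stretch $c\le1+\eps$, the algorithm rejects weight at most $11\eps W$ and has weighted flow-time $O(\gamma/\eps^2)\cdot\OPT$.
\end{corollary}

\begin{proof}
By Property~1 and Lemmas~\ref{lem:preempt} and~\ref{lem:backlog}, the rejected weight is at most $(2+1+8)\eps W$. By Lemmas~\ref{lem:buffer}--\ref{lem:queue}, the cost is at most $\Phi+2\Phi+4\Phi+1920\,\Phi/\eps$. Lemma~\ref{lem:opt} completes the proof.
\end{proof}

The corollary also applies to the instance truncated at any time. So the weight rejected by any time is at most $11\eps$ times the weight released by then.

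\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Take $c=\gamma=1$. The test returns a feasible schedule that finishes by $t$ and satisfies~\eqref{eq:test}, if there is one. With $d_j=C_j$, such a schedule is a plan. Apply Corollary~\ref{cor:all} with $\eps/11$ in place of $\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poly}}

\begin{proof}
We treat any fluid environment with rational data in which $\mathcal P$ has a polynomial-size linear description, possibly with auxiliary variables, or a polynomial-time separation oracle. Let $\tau_j$ be the largest time that a single task of $j$ needs when it runs alone at its maximum rate. We give a test with $c=1+\eps$ and $\gamma=8/\eps$.

Given $(B,t)$, let $g_0<\dots<g_L=t$ consist of $t$, the release times in $B$, and all points $r_j+2^h\tau_j<t$ with $j\in B$ and integer $h\ge0$. The variable $z_{fl}\ge0$ is the work done on task $f$ in $[g_{l-1},g_l]$. The variable $y_{jl}\ge0$ is the fraction of job $j$ declared complete at $g_l$. For a job $j$ and its tasks, these variables are zero unless $g_{l-1}\ge r_j$. The constraints are
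\begin{align*}
(z_{fl})_f&\in(g_l-g_{l-1})\,\mathcal P&&\forall l,\\
\sum_{l'\le l}z_{fl'}&\ge p_f\sum_{l'\le l}y_{jl'}&&\forall l,\ \forall j\in B,\ \forall\text{ tasks $f$ of $j$},\\
\sum_ly_{jl}&\le1&&\forall j\in B,\\
\sum_{j\in B}w_j\Bigl(1-\sum_ly_{jl}\Bigr)&\le\frac{\eps^2}4\,w(B),\\
\sum_{j\in B}w_j\sum_ly_{jl}\,(g_l-r_j)&\le\frac{\eps^2}4\,\Phi_B(t).
\end{align*}
The test fails if this program is infeasible.

Suppose that a feasible schedule of some $S\subseteq B$ finishes by $t$ and satisfies~\eqref{eq:test}. Let $z$ record its work; the first constraint holds because $\mathcal P$ is convex. For $j\in S$, set $y_{jl}=1$ at the first grid point $g_l\ge C_j$, and set all other $y$-variables to zero. Since $C_j-r_j\ge\tau_j$, we have $g_l-r_j\le2(C_j-r_j)$. As $\eps/\gamma=\eps^2/8$, all constraints hold. So the test does not fail.

Conversely, we turn any solution $(y,z)$ into a plan. Let $S=\{j:\sum_ly_{jl}\ge1-\eps/4\}$. The fourth constraint gives $w(B\setminus S)\le\eps w(B)$. For $j\in S$, let $d_j$ be the first grid point $g_l$ with $\sum_{l'\le l}y_{jl'}\ge1-\eps/2$. At least $\eps/4$ of the $y$-mass of $j$ lies at or after $d_j$, so
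\[
d_j-r_j\le\frac4\eps\sum_ly_{jl}\,(g_l-r_j).
\]
The last constraint now gives the second inequality of~\eqref{eq:plan}. During $[c\,g_{l-1},c\,g_l]$, run each task $f$ of a job in $S$ at rate $z_{fl}/(g_l-g_{l-1})$, and stop the task when it is done. These rates lie in $\mathcal P$. A task $f$ of $j$ does not start before $c\,r_j$. It is done by $c\,d_j$, because $(1+\eps)(1-\eps/2)\,p_f\ge p_f$. We therefore have a plan.

It remains to bound the running time. A test succeeds once the schedule that runs the tasks of $B$ one by one, after the last release in $B$, finishes by $t$ and satisfies~\eqref{eq:test}. This takes polynomially many doublings after each release. Hence there are polynomially many tests, each with a grid of polynomial size. There are at most $|\mathcal J|$ blocks and checkpoints, and an interruption can occur only at a delivery or at a breakpoint of $\pi$. So the algorithm runs in polynomial time. Corollary~\ref{cor:all}, with $\eps/11$ in place of $\eps$, gives the ratio $O(\gamma/\eps^2)=O(1/\eps^3)$.
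\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

\begin{proof}
We charge the algorithm only for the jobs that it completes. At time $0$, release a job of weight $1$ with a unit operation on each machine. The operations may be done in either order, but not simultaneously. The algorithm cannot reject this job while it is the only one. So it starts the second operation at some time $t\ge1$, on some machine $M$.

Let $\rho=1/(4\eps)$, $T=1/(8\eps)\ge2$ and $\eta=\eps^2$. At each of the times $t+\eta,t+2\eta,\dots$ up to $t+T$, release a job of weight $\rho\eta$ with a single operation of length $\eta$ on $M$. The adversary runs the first job on $M$ during $[0,1]$ and on the other machine during $[1,2]$, and it runs each short job on arrival. Its cost is at most $2+\rho T\eta\le3$.

The weight released by time $t+1$ is at most $1+\rho<1/\eps$, and the input could end at any moment. So the algorithm cannot reject the first job, and $M$ is occupied until $t+1$. The short jobs that it ever rejects have total length at most $\eps(1+\rho T)/\rho=4\eps^2+1/8\le1/4$. Hence, for $1\le x\le T$, the short jobs that are pending at time $t+x$ and are never rejected have total length at least
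\[
(x-\eta)-\tfrac14-(x-1)\ge\tfrac12 .
\]
Their weight is at least $\rho/2$. The algorithm therefore pays at least $(T-1)\rho/2\ge1/(128\eps^2)$.
\end{proof}

\end{document}
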